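# No Scott model of the λ-calculus has a recursively enumerable theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two closed λ-terms that are not βη-convertible but are equal in every reflexive cpo. This answers negatively the completeness problem of Honsell and Ronchi Della Rocca (Problem 22 of the TLCA list). We also show that the theory of every non-trivial reflexive cpo is $\Pi^0_2$-hard. The same holds in the stable, strongly stable, relational and weighted relational semantics. This proves the conjecture of Berline, Manzonetto and Salibra that no model in Scott's semantics or its refinements has a recursively enumerable theory.

## 1. Introduction

Clairambault and Forest [CF] determine what the coefficients of the weighted relational model count for simply typed terms, and leave the untyped case to future work. A basic question in the untyped case is whether a model can record so much that it identifies only convertible terms.

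This question predates quantitative semantics. Honsell asked in 1983 whether some reflexive cpo has theory exactly λβ or λβη [HR, Hon]. Carraro and Salibra call the equational completeness of Scott's semantics one of the most outstanding open problems of the λ-calculus [CS2]. Berline, Manzonetto and Salibra conjectured a strong negative answer: no model in the continuous, stable or strongly stable semantics has a recursively enumerable (r.e.) equational theory [BMS, Conjecture 1].

### Previous results

To my knowledge, the strongest earlier results are these.

- If Scott continuity is weakened to $\omega_1$-continuity, there is a model with theory λβη (Di Gianantonio, Honsell and Plotkin [DHP]).
- In an ordered model with theory λβ or λβη, distinct denotations of closed terms are incomparable (Selinger [Sel]).
- No graph model has theory λβ (Bucciarelli and Salibra [BS]).
- No *effective* model has theory λβ or λβη, and no *effective* stable or strongly stable model has an r.e. theory [BMS]. That paper leaves its conjecture open even for effective graph models.
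- Some equation outside λβη holds in all *extensional reflexive Scott domains*, and their *order* theories are not r.e. (Carraro and Salibra [CS1]).
- Every *relational graph model* equates terms with the same Böhm tree (Breuvart, Manzonetto and Ruoppolo [BMR]).

### The new result

A *reflexive object* in a cartesian closed category is an object $D$ with morphisms $\mathrm{app}:D\to(D\Rightarrow D)$ and $\mathrm{lam}:(D\Rightarrow D)\to D$ such that $\mathrm{app}\circ\mathrm{lam}=\mathrm{id}$. In this paper, a **model** is any reflexive object in one of the following categories:

- **(a)** directed-complete posets (dcpos) and Scott-continuous maps;
- **(b)** dI-domains and stable maps [Ber], or dI-domains with coherence and strongly stable maps [BE];
- **(c)** the Kleisli category of the weighted relational model over any continuous commutative semiring [LMMP].

In (c), the Boolean semiring gives the relational model, and $\mathbb N\cup\{\infty\}$ gives the model studied in [CF]. We do not assume extensionality or effectivity. In (a) the dcpo need not be algebraic, continuous or bounded complete. In (c) the morphisms app and lam need not be linear.

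The *theory* of a model is the set of equations between closed terms that it satisfies. The model is *non-trivial* if some equation fails in it.

**Theorem 1.**

1. For every consistent r.e. λ-theory $\mathcal T$, there is an equation between closed terms that holds in every model and does not belong to $\mathcal T$.
2. From any computable sequence of equations between closed terms, one can compute a single equation that is equivalent, in every model, to their conjunction.
3. The theory of every non-trivial model is $\Pi^0_2$-hard under many-one reductions.

Part 1 with $\mathcal T=\lambda\beta\eta$ settles Problem 22, for both λβ and λβη. Part 3 proves the conjecture of [BMS]. Its bound is optimal: the theory of $P\omega$ is equality of Böhm trees [Bar], which is $\Pi^0_2$.

### Method

In quantitative semantics, sufficiently large Church numerals become indistinguishable once the number of resource accesses is bounded. A program that keeps testing larger and larger numerals therefore has approximants that eventually fail a test, although the program itself never does. By continuity, the branch taken on failure constrains the denotation of the program.

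Section 3 isolates this property and derives Theorem 1 from it. Section 4 verifies it for (b) and (c). An arbitrary dcpo has no given notion of finite approximation, so the main work, in Section 5, is to construct the approximants. Section 6 gives a one-line equation that suffices for Scott domains and continuous lattices.

## 2. Conventions

Put
$$I=\lambda x.x,\quad K=\lambda xy.x,\quad F=\lambda xy.y,\quad \Delta=\lambda x.xx,\quad \langle X,Y\rangle=\lambda z.zXY,$$
and let $c_n=\lambda fz.f^nz$. A model is non-trivial exactly when $K\ne F$ in it.

We use two standard facts [Bar, Chapters 6 and 8]. Finite systems of fixed-point equations have solutions up to β-conversion. For every computable sequence $(P_n)$ of closed terms there is a closed $P$ with $Pc_n=_\beta P_n$ for all $n$. Both constructions are effective.

In each category (a)–(c), the hom-sets are dcpos, and composition, pairing and currying are continuous. In (b) the order is the stable order. The points $1\to D$ of a model therefore form a dcpo with a continuous application. Closed terms denote points, and β-conversion is valid, also for terms with points as parameters. We write a term for its denotation. In case (a), points are elements of $D$, and $\lambda x.M$ denotes $\mathrm{lam}(d\mapsto M[d/x])$.

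A subset of a dcpo is *closed* if it is downward closed and closed under directed joins. Continuous preimages of closed sets are closed. In particular:

> **(C)** If $f$ is continuous and $f(x)\sqsubseteq b$ for all $x\in S$, then $f(x)\sqsubseteq b$ for all $x$ in the closure of $S$.

## 3. Fragile models

### The term $Q$

Let $M_0,M_1,\dots$ be a computable enumeration of all closed terms. Choose closed terms $E$ and $R$ such that
$$Ec_nc_m=_\beta\begin{cases}K&\text{if }n=m,\\F&\text{if }n\ne m,\end{cases}$$
$$Rc_n=_\beta\lambda e.\,e\,(e\,(\cdots(e\,(KK)\,M_n)\cdots)\,M_1)\,M_0 .$$
Define
$$
\begin{aligned}
N&=\lambda xfz.\,x\,(\lambda y.fy)\,z,\\
\Phi&=\lambda pve.\,e\,\bigl(e\,(Rve)\,p\bigr)\,(KF),\\
\Psi&=\lambda pav.\,\Delta\bigl(\Phi\,p\,v\,(Ev(av))\bigr),\\
Q&=\Psi\,\Delta\,N .
\end{aligned}
$$
We have $Nc_n=_\beta c_n$ and $\Phi\,p\,c_nK=_\beta Rc_nK=_\beta KK$. Since $\Delta(KK)=_\beta K$,
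$$Qc_n=_\beta K\qquad\text{for every }n. \tag{1}$$

**Definition.** A model is **fragile** if $Q$ lies in the closure of the set
$$B=\{q\sqsubseteq Q:\ qc_k\sqsubseteq F\text{ for some }k\}.$$

**Theorem 2.** Every model is fragile.

We prove this in Sections 4 and 5. First we deduce Theorem 1.

### A coinduction principle

**Lemma 3.** From computable sequences $(A_{0,n})_n$ and $(A_{1,n})_n$ of closed terms, one can compute closed terms $X_{i,n}$, for $i\in\{0,1\}$ and $n\in\mathbb N$, such that:

1. $X_{i,n}=_\beta A_{i,n}X_{i,n+1}$;
2. every fragile model satisfying $A_{0,n}=A_{1,n}$ for all $n$ also satisfies $X_{0,0}=X_{1,0}$.

*Proof.* Choose closed terms $A_i$ with $A_ic_n=_\beta A_{i,n}$. Let $\mathsf{succ}$ define the successor on numerals. Take closed solutions $G_0,G_1$ of
$$G_i=_\beta\lambda nq.\,A_i\,n\,\Bigl(q\,n\,\bigl(G_i(\mathsf{succ}\,n)\,q\bigr)\,\bigl(G_{1-i}(\mathsf{succ}\,n)\,Q\bigr)\Bigr).$$
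Put $X_{i,n}=G_ic_nQ$. For every $q$,
$$G_ic_nq=A_{i,n}\bigl(qc_n\,(G_ic_{n+1}q)\,X_{1-i,n+1}\bigr). \tag{2}$$
Taking $q=Q$ and using (1) proves the first assertion.

Now consider a fragile model in which $A_{0,n}=A_{1,n}$ for all $n$. Let $q\in B$, with $qc_k\sqsubseteq F$. We show by downward induction on $n\le k$ that
$$G_ic_nq\sqsubseteq X_{1-i,n}.$$
For $n=k$, equation (2) gives
$$G_ic_kq\sqsubseteq A_{i,k}X_{1-i,k+1}=A_{1-i,k}X_{1-i,k+1}=X_{1-i,k}.$$
For $n<k$ we have $qc_n\sqsubseteq Qc_n=K$, so
$$G_ic_nq\sqsubseteq A_{i,n}(G_ic_{n+1}q)\sqsubseteq A_{i,n}X_{1-i,n+1}=X_{1-i,n}.$$
Thus $G_ic_0q\sqsubseteq X_{1-i,0}$ for all $q\in B$. By fragility and (C), this also holds for $q=Q$. Hence $X_{i,0}\sqsubseteq X_{1-i,0}$ for both values of $i$. ∎

### Proof of Theorem 1 from Theorem 2

For a Turing machine $e$, run on empty input, put
$$(A_{0,n},A_{1,n})=\begin{cases}(KK,\,KF)&\text{if $e$ halts within $n$ steps},\\(I,\,I)&\text{otherwise.}\end{cases}$$
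Let $U_e=X_{0,0}$ and $V_e=X_{1,0}$ be given by Lemma 3. They are computable from $e$ and satisfy:

- **(H1)** If $e$ halts, then $U_e=_\beta K$ and $V_e=_\beta F$.
- **(H2)** If $e$ does not halt, then $U_e=V_e$ in every model.

*Part 1.* By Kleene's recursion theorem, there is a machine $e$ that enumerates $\mathcal T$ and halts exactly when it finds the equation $U_e=V_e$. If $e$ halted, (H1) would put $K=F$ in $\mathcal T$, contradicting consistency. So $e$ does not halt. The equation is therefore outside $\mathcal T$, and it holds in every model by (H2).

*Part 2.* Given equations $P_{0,n}=P_{1,n}$, apply Lemma 3 with $A_{i,n}=\lambda s.\langle P_{i,n},s\rangle$. If all these equations hold in a model, then so does $X_{0,0}=X_{1,0}$. Conversely, $X_{i,n}=_\beta\langle P_{i,n},X_{i,n+1}\rangle$, so each given equation follows from $X_{0,0}=X_{1,0}$ by applying projections.

*Part 3.* By (H1) and (H2), a non-trivial model satisfies
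$$\langle U_e,V_e\rangle=\langle K,F\rangle \tag{3}$$
if and only if $e$ halts. Every $\Pi^0_2$ set has the form $\{x:\text{$e(x,n)$ halts for all $n$}\}$, with $e(x,n)$ computable. Apply Part 2 to the equations (3) for $e(x,0),e(x,1),\dots$. This computes from $x$ one equation that holds in the model exactly when $x$ belongs to the set. ∎

## 4. Stable and quantitative models are fragile

Let $\nu:D\to D$ be the morphism interpreting the body $\lambda fz.\,x(\lambda y.fy)z$ of $N$, with free variable $x$.

**Lemma 4.** Suppose that $\nu$ is a directed join of morphisms $\nu_i$, and that for each $i$ there are $n\ne m$ with $\nu_i\circ c_n=\nu_i\circ c_m$. Then the model is fragile.

*Proof.* Let $a_i$ be the point obtained by currying $\nu_i$ and composing with lam. Then $a_ix=\nu_i\circ x$ for every point $x$, and $\bigsqcup_i a_i=N$. So $Q$ is the directed join of the points $q_i=\Psi\Delta a_i$.

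Given $i$, take $n\ne m$ as in the hypothesis. Then $a_ic_n=a_ic_m\sqsubseteq Nc_m=c_m$, so $Ec_n(a_ic_n)\sqsubseteq F$. Therefore
$$q_ic_n\sqsubseteq\Delta(\Phi\,\Delta\,c_nF)=\Delta(KF)=F.$$
Hence every $q_i$ belongs to $B$. ∎

**Case (b).** In a dI-domain, every element is the join of the complete primes below it [Win], and each such prime has finitely many elements below it. For a finite set $S$ of primes, downward closed among the primes, put
$$\pi_S(x)=\bigsqcup\{s\in S:s\sqsubseteq x\}.$$
The primes below $\pi_S(x)$ are exactly the members of $S$ below $x$. So $\pi_S$ is continuous, has finite image, and preserves binary meets. Also
$$\pi_S(x)=\pi_{S'}(x)\sqcap\pi_S(y)\qquad\text{for }x\sqsubseteq y,\ S\subseteq S'.$$
Thus the $\pi_S$ are stable and directed in the stable order, and their join is the identity.

If $D$ carries a coherence, $\pi_S$ sends each coherent set to a set below it in the Egli–Milner order. That set is coherent by the definition of a coherence. As $\pi_S$ preserves finite non-empty meets, it is strongly stable.

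In both categories, $\pi_S\circ\nu$ has finite image, so it identifies two numerals. Lemma 4 applies.

**Case (c).** A morphism $X\to Y$ is a $Y$-indexed family of formal power series in variables indexed by $X$. Composition is substitution, and the order is coefficientwise. Evaluation $(D\Rightarrow D)\times D\to D$ is
$$f(z)_d=\sum_\mu f_{\mu,d}\,z^\mu,$$
where $\mu$ ranges over the finite multisets on $D$.

Let $T=(D\Rightarrow D)\Rightarrow(D\Rightarrow D)$. A point of $T$ is a $D$-indexed family of series in the variables $f_{\mu,d}$ and $z_d$. The typed numeral $\underline n$ is the family $f^n(z)$. Let $\tau_k:T\to T$ be the linear projection that deletes all monomials of degree at least $k$ in the $f$-variables. The $\tau_k$ increase to the identity.

By induction on $k$, every monomial of $f^k(z)$ that contains a $z$-variable has degree at least $k$ in the $f$-variables. Substituting $f(z)$ for $z$ therefore does not change the part of $f$-degree below $k$. Hence
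$$\tau_k\circ\underline k=\tau_k\circ\underline{k+1}.$$
In the internal language of the category, define $r:D\to T$ and $s:T\to D$ by
$$r(x)=\lambda g.\,\mathrm{app}\bigl(\mathrm{app}(x)(\mathrm{lam}\,g)\bigr),\qquad s(t)=\mathrm{lam}\bigl(\lambda u.\,\mathrm{lam}(t(\mathrm{app}\,u))\bigr).$$
Then $s\circ r=\nu$. Also $r\circ c_n=\underline n$, because $\mathrm{app}\circ\mathrm{lam}=\mathrm{id}$. So Lemma 4 applies to $\nu_k=s\circ\tau_k\circ r$.

**Remark.** Clairambault and Forest construct a cartesian closed functor $\mathbf{Thin}_!\to\mathbf{WRel}_!$ that counts positive witnesses [CF, §4.2]. It sends any object that is reflexive up to isomorphism to a model of type (c). Theorem 1 therefore applies to equality of witness counts in every such thin-span model. We make no claim about isomorphism of the spans themselves.

## 5. Every reflexive dcpo is fragile

Fix a reflexive dcpo $D$. We will construct a continuous map $\ell\sqsubseteq\mathrm{id}$ whose values lie below every closed term. We then use $\ell$ to lower $Q$ at large numerals. For these lowerings to converge back to $Q$, the map $\ell$ must have enough fixed points.

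### 5.1 A criterion for a least element

The next lemma combines the Cantor–Lawvere diagonal argument with a chain argument in the style of Davis [Dav].

**Lemma 5.** Let $O$ be a non-empty dcpo with a continuous binary operation. Suppose that every continuous map $O\to O$ has the form $y\mapsto uy$ for some $u\in O$. Then $O$ has a least element.

*Proof.* Every continuous $f:O\to O$ has a fixed point: if $u$ represents $y\mapsto f(yy)$, then $uu=f(uu)$.

We first show that every chain has a lower bound. Otherwise there is a strictly decreasing transfinite sequence $(x_\alpha)$ with no lower bound. Let $\alpha(y)$ be the least index with $y\not\sqsubseteq x_{\alpha(y)}$, and put $f(y)=x_{\alpha(y)}$.

If $y\sqsubseteq y'$, then $\alpha(y')\le\alpha(y)$, so $f$ is monotone. If $Y$ is directed with join $y$, then some $y'\in Y$ is not below $x_{\alpha(y)}$, and so $\alpha(y')=\alpha(y)$. Hence $f$ is continuous. But $y\not\sqsubseteq f(y)$ for all $y$, so $f$ has no fixed point, a contradiction.

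By Zorn's lemma, every element is now above a minimal element. It remains to show that there is only one minimal element. Suppose there are at least two.

Assume first that every $y$ is above exactly one minimal element $\mu(y)$. Then $\mu$ is constant on directed sets. Choose distinct minimal elements $x_0,x_1$. Send $y$ to $x_1$ if $\mu(y)=x_0$, and to $x_0$ otherwise. This map is continuous and has no fixed point, a contradiction.

So some distinct minimal elements $x_0,x_1$ have a common upper bound $t$. Define
$$f(y)=\begin{cases}t&\text{if $y$ is not minimal},\\x_1&\text{if $y$ is minimal and }yy=x_0,\\x_0&\text{if $y$ is minimal and }yy\ne x_0.\end{cases}$$
This map is monotone. It is continuous because a directed set is either a singleton or contains a non-minimal element.

Let $u$ represent $f$, and choose a minimal $m\sqsubseteq u$. Then $mm\sqsubseteq um=f(m)$. Since $f(m)$ is minimal, $mm=f(m)$. This contradicts the definition of $f$. ∎

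### 5.2 Idempotents below all terms

Put
$$Z=\{z\in D:z\sqsubseteq M\text{ for every closed term }M\},\qquad \Pi=\{m\in Z:mm=m\}.$$
The set $Z$ is closed, and $\Pi$ is closed under directed joins. Elements of $\Pi$ other than $\bot$ do occur, for example in Park's model [Par, HR].

For $m\in\Pi$ and $y\in D$, write
$$m\wedge y=\Delta(my).$$
This is continuous in $y$.

**Lemma 6.** Let $m\in\Pi$.

1. The set ${\uparrow}m=\{y:m\sqsubseteq y\}$ contains all closed terms and is closed under application.
2. If $z\in Z$, then $zz\sqsubseteq z$ and $zz\in\Pi$.
3. $m\wedge y$ is the greatest element of $\Pi$ below both $m$ and $y$.
4. If $f:D\to D$ is continuous and $m\wedge y\sqsubseteq f(y)$ for all $y$, then $m\sqsubseteq\mathrm{lam}(f)$.

*Proof.* (1) The first assertion holds because $m\in Z$. If $m\sqsubseteq x,y$, then $m=mm\sqsubseteq xy$.

(2) We have $zz\sqsubseteq Iz=z$, so $zz\in Z$. Applying this to $zz$ gives $(zz)(zz)\sqsubseteq zz$. Conversely, $z\sqsubseteq\lambda x.(xx)(xx)$, so $zz\sqsubseteq(zz)(zz)$.

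(3) For every closed $M$ we have $my\sqsubseteq KMy=M$, so $my\in Z$. Also $my\sqsubseteq Iy=y$. By (1), $m\sqsubseteq Km$, so $my\sqsubseteq Kmy=m$. By (2), $m\wedge y$ is therefore an element of $\Pi$ below $m$ and $y$. If $m'\in\Pi$ is below both, then $m'=\Delta(m'm')\sqsubseteq\Delta(my)$.

(4) By (1),
$$m\sqsubseteq(\lambda xy.\Delta(xy))\,m=\mathrm{lam}(y\mapsto m\wedge y)\sqsubseteq\mathrm{lam}(f).\qquad∎$$

### 5.3 A part of $\Pi$ that has joins

From now on, *join* always means least upper bound in $D$. Define subsets of $\Pi$ by transfinite recursion:
$$\Gamma_\alpha=\Bigl\{m\in\Pi:\ \text{every }m'\in\Pi\text{ with }m'\sqsubset m\text{ is the join of a subset of }\textstyle\bigcup_{\beta<\alpha}\Gamma_\beta\Bigr\}.$$
Here $\sqsubset$ is the strict order. The sets $\Gamma_\alpha$ increase, so they stabilize at a set $\Gamma$. The *rank* of $m\in\Gamma$ is the least $\alpha$ with $m\in\Gamma_\alpha$. For $m\in\Pi$,
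$$m\in\Gamma\iff\text{every }m'\in\Pi\text{ with }m'\sqsubset m\text{ is the join of a subset of }\Gamma. \tag{4}$$
In particular, $\Gamma$ is downward closed in $\Pi$.

**Lemma 7.** Every subset of $\Gamma$ has a join.

*Proof.* By directed completeness, a set has a join whenever all its finite subsets do. So it suffices to treat a finite set $\{m_1,\dots,m_k\}\subseteq\Gamma$, where $k\ge0$.

We use induction on the multiset of its ranks, in the well-founded multiset order [DM]. The induction hypothesis gives:

> **(∗)** Replace one or more of the $m_i$, each by an arbitrary set of elements of $\Gamma$ of rank smaller than its own. The resulting set has a join.

Indeed, every finite subset of the resulting set has a smaller multiset of ranks.

If some $m_i$ is a join of elements of $\Gamma$ of smaller rank, replacing it by those elements does not change the upper bounds. Then (∗) finishes the proof. So assume that no $m_i$ is such a join, and put
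$$O={\uparrow}m_1\cap\dots\cap{\uparrow}m_k,$$
with $O=D$ if $k=0$. By Lemma 6(1), $O$ is a non-empty dcpo closed under application. We must show that it has a least element. We do so by checking the hypothesis of Lemma 5.

*Step 1: $D\setminus O$ is closed.* Let $Y$ be directed, with $m_i\sqsubseteq\bigsqcup Y$. Then
$$m_i=m_i\wedge\bigsqcup Y=\bigsqcup_{y\in Y}(m_i\wedge y).$$
If no $y\in Y$ were above $m_i$, each $m_i\wedge y$ would be strictly below $m_i$. Each would then be a join of elements of $\Gamma$ of rank smaller than that of $m_i$. So $m_i$ would be such a join too, contrary to our assumption. Thus the complement of each ${\uparrow}m_i$ is closed, and so is the finite union of these complements.

*Step 2: a map on $D\setminus O$.* Let $y\notin O$. Each $m_i\wedge y$ either equals $m_i$ or is a join of elements of $\Gamma$ of rank smaller than that of $m_i$. The second alternative occurs at least once. By (∗), the join
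$$h(y)=\bigsqcup_{i}(m_i\wedge y)$$
exists. It lies below every element of $O$. The map $h$ is continuous on $D\setminus O$, since it is a pointwise join of continuous maps.

*Step 3: representability.* Let $f:O\to O$ be continuous. Extend it to $\tilde f:D\to D$ by using $h$ outside $O$. The extension is monotone, since every value of $h$ lies below every value of $f$. It is continuous by Step 1: a directed set with join in $O$ is eventually in $O$, and a directed set with join outside $O$ lies entirely outside $O$.

For all $i$ and all $y\in D$, we have $m_i\wedge y\sqsubseteq\tilde f(y)$. By Lemma 6(4), $\mathrm{lam}(\tilde f)\in O$, and this element represents $f$.

By Lemma 5, $O$ has a least element, which is the required join. ∎

We can now define
$$\ell(y)=\bigsqcup\{g\in\Gamma:g\sqsubseteq y\}.$$

**Lemma 8.**

1. The map $\ell$ is continuous. It satisfies $\ell(y)\sqsubseteq y$ and $\ell(y)\in Z$ for all $y$, and it fixes every element of $\Gamma$.
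2. For every $m\in\Pi\setminus\Gamma$, there is $m'\in\Pi$ with $m'\sqsubset m$ and $\ell(m')\ne m'$. In particular, $m'\notin\Gamma$.
3. The set $\Gamma$ is closed under directed joins.

*Proof.* (1) Since $\Gamma$ is downward closed in $\Pi$, we have $\ell(y)=\bigsqcup_{g\in\Gamma}(g\wedge y)$. This is a pointwise join of continuous maps. Every closed term is an upper bound of $\Gamma$, so $\ell(y)\in Z$. The other assertions are immediate.

(2) Every fixed point of $\ell$ is the join of a subset of $\Gamma$. Apply (4).

(3) Let $m=\bigsqcup_i g_i$ be a directed join of elements of $\Gamma$, so that $m\in\Pi$. If $m'\in\Pi$ and $m'\sqsubseteq m$, then
$$m'=m'\wedge m=\bigsqcup_i(m'\wedge g_i).$$
Each $m'\wedge g_i$ belongs to $\Gamma$. By (4), $m\in\Gamma$. ∎

### 5.4 Two approximation steps

**Lemma 9.** Let $f:D\to D$ be continuous. Let $(S_i)$ be a family of closed sets, directed under reverse inclusion, with $f(\bigcap_iS_i)\subseteq\Gamma$. Then the maps
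$$f_i(x)=\begin{cases}\ell(f(x))&\text{if }x\in S_i,\\f(x)&\text{otherwise}\end{cases}$$
are continuous and form a directed family with join $f$.

*Proof.* Each $f_i$ is monotone, because $S_i$ is downward closed and $\ell\sqsubseteq\mathrm{id}$. A directed set with join in $S_i$ lies in $S_i$. A directed set with join outside $S_i$ is eventually outside $S_i$. Hence $f_i$ is continuous.

Shrinking $S_i$ increases $f_i$, so the family is directed. If $x$ is outside some $S_i$, then $f_i(x)=f(x)$ for that $i$. Otherwise $f(x)\in\Gamma$, and $f_i(x)=f(x)$ for every $i$. ∎

The first approximation step removes the idempotents outside $\Gamma$.

**Lemma 10.** The element $\Delta$ is a directed join of elements $p$ with the following property:
$$\text{if }m\in\Pi\text{ and }m\sqsubseteq p,\text{ then }m\in\Gamma. \tag{5}$$

*Proof.* Let $\mathcal C$ be the family of closed subsets $C$ of the dcpo $\Pi$ such that:

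- $\Gamma\subseteq C$;
- every element of $\Pi\setminus\Gamma$ is above an element of $C\setminus\Gamma$.

This family contains $\Pi$. It is closed under binary intersections: below a given element of $\Pi\setminus\Gamma$, choose one in $C_1\setminus\Gamma$, and below that choose one in $C_2\setminus\Gamma$.

We claim that $\bigcap\mathcal C=\Gamma$. Let $m\in\Pi\setminus\Gamma$. By Lemma 8(2), choose $m'\sqsubset m$ in $\Pi\setminus\Gamma$, and put
$$C=\{x\in\Pi:x\sqsubseteq m'\}\ \cup\ \{x\in\Pi:m'\wedge x\in\Gamma\}.$$
Both sets are closed in $\Pi$, the second by Lemma 8(3). The second contains $\Gamma$. If $x\in\Pi$ is outside $C$, then $m'\wedge x$ is an element of $C\setminus\Gamma$ below $x$. So $C\in\mathcal C$. Finally, $m\notin C$, because $m\not\sqsubseteq m'$ and $m'\wedge m=m'\notin\Gamma$. This proves the claim.

Apply Lemma 9 to $f(z)=zz$ and the sets
$$S_C=\{z\in Z:zz\in C\},\qquad C\in\mathcal C.$$
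These sets are closed, since $Z$ is closed and $f$ maps $Z$ continuously into $\Pi$. By the claim, $f$ maps their intersection into $\Gamma$. So the elements $p_C=\mathrm{lam}(f_C)$ are directed, with join $\mathrm{lam}(f)=\Delta$.

It remains to check (5). Suppose that $m\in\Pi\setminus\Gamma$ and $m\sqsubseteq p_C$. Choose an element of $C\setminus\Gamma$ below $m$, and apply Lemma 8(2) to it. We obtain $m'\in C$ with $m'\sqsubseteq p_C$ and $\ell(m')\ne m'$. Since $m'm'=m'$, we have $m'\in S_C$. Therefore
$$m'=m'm'\sqsubseteq p_C\,m'=\ell(m'm')=\ell(m')\sqsubseteq m',$$
a contradiction. ∎

The second step lowers the values at large numerals.

**Lemma 11.** If $p\sqsubseteq\Delta$ satisfies (5), then $\Psi pN$ is a directed join of elements of $B$.

*Proof.* We have $\Psi pN=\mathrm{lam}(f)$, where
$$f(v)=\Delta\bigl(\Phi\,p\,v\,(Ev(Nv))\bigr).$$
Let $L_k$ be the closure of $\{c_n:n\ge k\}$. We show that $f$ maps $\bigcap_kL_k$ into $\Gamma$. Fix $v$ in this intersection, and put $e=Ev(Nv)$.

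*First, $e\sqsubseteq K$.* The continuous map $x\mapsto Ex(Nx)$ equals $K$ on every numeral. Apply (C), using $v\in L_0$.

*Second, $e\sqsubseteq F$.* For fixed $n$, we have $Ec_n(Nc_m)=F$ for all $m>n$. Since $v\in L_{n+1}$, (C) gives $Ec_n(Nv)\sqsubseteq F$. This holds for every $n$. Apply (C) again, to the map $x\mapsto Ex(Nv)$, using $v\in L_0$.

It follows that $exy\sqsubseteq x$ and $exy\sqsubseteq y$ for all $x,y\in D$. By the definition of $R$,
$$Rc_ne\sqsubseteq M_j\qquad\text{whenever }n\ge j.$$
Since $v\in L_j$, applying (C) to $x\mapsto Rxe$ gives $Rve\sqsubseteq M_j$. The $M_j$ enumerate all closed terms, so $Rve\in Z$.

Now put
$$z=\Phi\,p\,v\,e=e\,\bigl(e\,(Rve)\,p\bigr)\,(KF).$$
Then $z\sqsubseteq Rve$ and $z\sqsubseteq p$. In particular $z\in Z$. By Lemma 6(2), $f(v)=zz$ belongs to $\Pi$ and lies below $p$. By (5), $f(v)\in\Gamma$.

Lemma 9 therefore applies to $f$ and the sets $L_k$. The elements $q_k=\mathrm{lam}(f_k)$ are directed, with join $\Psi pN\sqsubseteq Q$. Since $c_k\in L_k$,
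$$q_kc_k=\ell(f(c_k))\in Z.$$
In particular $q_kc_k\sqsubseteq F$, so $q_k\in B$. ∎

**Proof of Theorem 2.** Cases (b) and (c) were proved in Section 4. In case (a), Lemma 10 expresses $Q=\Psi\Delta N$ as a directed join of elements $\Psi pN$, where $p\sqsubseteq\Delta$ satisfies (5). By Lemma 11, each of these lies in the closure of $B$. Hence so does $Q$. ∎

This completes the proof of Theorem 1.

## 6. A short equation for the classical models

The equation in Theorem 1(1) comes from the recursion theorem and is large. A much smaller one works when the identity of $D$ is a directed join of continuous maps with finite image. This covers all continuous lattices, Scott domains and bifinite domains, whether or not the model is extensional.

**Proposition 12.** Let $W=\lambda wx.\,ww(xc_2)$. The equation
$$WWc_2=WWc_3$$
holds in every such reflexive dcpo, and its two sides are not βη-convertible.

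*Proof.* For $n\ge1$ we have $c_nc_2=_\beta c_{2^n}$, and hence $WWc_n=_\beta WWc_{2^n}$. Define
$$a_0=2,\quad b_0=3,\quad a_{k+1}=2^{a_k},\quad b_{k+1}=2^{b_k}.$$
For each $m\ge1$, we have $a_k\equiv b_k\pmod m$ for all large $k$. This follows by induction on $m$, since for $m>1$ the sequence $2^x\bmod m$ is eventually periodic with a period smaller than $m$. On the other hand, $a_k<b_k<a_{k+1}$, so the two sequences have no common value.

*Validity.* Write $\mathrm{id}=\bigsqcup_i\pi_i$, a directed join of continuous maps with finite image. Put
$$g_i(y)=\pi_i(c_2y),\qquad t_i=\mathrm{lam}(g_i),\qquad w_i=\lambda wx.\,ww(xt_i).$$
Then $\bigsqcup t_i=c_2$ and $\bigsqcup w_i=W$, and
$$w_iw_ix=w_iw_i(xt_i)\sqsubseteq w_iw_i(xc_2).$$
Since $g_i$ has finite image, the sequence $c_nt_i=\mathrm{lam}(g_i^n)$ is eventually periodic in $n$. So $c_{a_k}t_i=c_{b_k}t_i$ for some $k$. For this $k$,
$$w_iw_ic_2\sqsubseteq w_iw_ic_{a_k}=w_iw_i(c_{a_k}t_i)=w_iw_i(c_{b_k}t_i)\sqsubseteq WWc_{b_{k+1}}=WWc_3.$$
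Taking the join over $i$ gives $WWc_2\sqsubseteq WWc_3$. The converse is symmetric.

*Non-convertibility.* Consider the closed terms generated by
$$H::=WW\ \mid\ \lambda x.\,H\,(x\,c_2\cdots c_2),$$
with at least one copy of $c_2$ in the second clause. Inspection of the redexes shows that this set is closed under βη-reduction.

It follows that every reduct of $WWc_2$ has the form $HX$ with $X=_{\beta\eta}c_{a_k}$ for some $k$. Likewise, every reduct of $WWc_3$ has the form $HX$ with $X=_{\beta\eta}c_{b_l}$ for some $l$. A common reduct would force $a_k=b_l$, which is impossible. By the Church–Rosser theorem, the two terms are not convertible. ∎
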